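\documentclass{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{Teo}{Theorem}[section]
\newtheorem{Cor}[Teo]{Corollary}
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Lem}[Teo]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Exam}[Teo]{Example}
\newtheorem{remark}[Teo]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Pat}{\mathcal P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Lipschitz geometry and combinatorics of definable germs]{Lipschitz geometry and combinatorics of definable germs of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Lipschitz geometry, Real singularities, H\"older complexes, PL topology}
\subjclass{51F30, 14P10, 03C64, 57Q25}

\begin{abstract}
We classify, up to definable bi-Lipschitz homeomorphisms, compact sets and closed germs of any dimension which are semialgebraic, or definable in a polynomially bounded o-minimal structure over the reals. Each of them is equivalent to a ``H\"older complex'', a set described in logarithmic coordinates by polyhedral cones. We define subdivisions of H\"older complexes by finitely many piecewise linear conditions, and prove that two sets are outer bi-Lipschitz equivalent exactly when their complexes have a common subdivision. The inner and ambient classifications follow. The main step is an extension theorem for bi-Lipschitz maps to cells that are balls at every scale.
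\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the bi-Lipschitz classification of real semialgebraic singularities, and of singularities definable in a polynomially bounded o-minimal structure. We give a combinatorial classification which is valid in every dimension.

A definable set carries the outer metric, which is the restriction of the Euclidean distance, and the inner metric, given by the lengths of paths. Mostowski \cite{Mostowski} and Parusi\'nski \cite{Parusinski} proved that the Lipschitz types of complex analytic and of subanalytic sets have no moduli. One therefore expects these types to be described by discrete data, in the way that topological types are described by simplicial complexes.

For the inner metric such data were found by Birbrair \cite{B} for real surface germs, and by Birbrair, Neumann and Pichon \cite{BNP} for normal complex surfaces. The outer metric is harder already for real surfaces. The ``pizza'' of \cite{BFGG} describes the union of a plane and the graph of a function. Gabrielov and Souza \cite{GS} isolated the abnormal parts of a surface germ, and classified the ``snakes'' among them up to a weak form of outer equivalence (see also \cite{CMS}). Birbrair and Gabrielov \cite{BG} classified normal pairs of H\"older triangles.

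In arbitrary dimension the closest earlier result is the Lipschitz triangulation theorem of Valette \cite{V05,V08}. It describes the metric of a definable set by finitely many monomials on a simplicial complex, but does not say when two different descriptions give the same Lipschitz type. In topology the corresponding question is answered by the Hauptvermutung of Shiota and Yokoi \cite{SY,Shiota}: two finite simplicial complexes are definably homeomorphic if, and only if, they have isomorphic subdivisions. Our main result is a theorem of the same form for Lipschitz geometry.

In Section \ref{sec:complexes} we define H\"older complexes of any dimension. The name comes from \cite{B}. In logarithmic coordinates a H\"older complex is a finite union of polyhedral cones, like the logarithmic limit sets of \cite{Alessandrini} and the toric cubes of \cite{BGV}. Proposition \ref{prop:existence} states that every compact definable set is outer bi-Lipschitz equivalent to a H\"older complex. It is a variant of Valette's theorem, and is proved by his method.

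In Section \ref{sec:cells} we introduce Lipschitz cells, the sets whose blow-ups at all points and scales are open balls, also after division by their symmetries. For a union of cells of a H\"older complex, this property can be read from finitely many explicit polyhedra (Proposition \ref{prop:criterion}). Section \ref{sec:PL} contains the tools from piecewise linear topology.

Section \ref{sec:extension} is the technical core of the paper. Theorem \ref{teo:extension} states that an outer bi-Lipschitz homeomorphism extends to attached Lipschitz cells, provided that they are visible at the same places and scales. It plays the role of the Alexander trick. Coning cannot be used directly, since a cell may be thin, may have cusps, and may be tangent to the rest of the set.

In Section \ref{sec:main} we define subdivisions of H\"older complexes. The idea of recognizing a subdivision by the preimages of cells goes back to the work of Cohen \cite{Cohen} on PL maps. Theorem \ref{teo:realization} states that subdivisions are exactly the maps of exponents induced by definable bi-Lipschitz homeomorphisms. Theorems \ref{teo:main} and \ref{teo:germs} state that two compact sets, or two germs, are definably outer bi-Lipschitz equivalent if, and only if, their H\"older complexes have a common subdivision. No assumption is made on the dimension or on the singularities. The same theorems cover inner equivalence, ambient equivalence, and sets with marked Lipschitz functions.

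As in PL topology, the complete invariant is a finite object considered up to subdivision. We do not select a canonical representative, and in high dimensions no algorithm can do so (see Remark \ref{rem:markov}).

\section{H\"older complexes: basic definitions and results}\label{sec:complexes}

We fix a polynomially bounded o-minimal structure over $\R$ with the field of exponents $\F$. Sets and maps are definable in it, except that we also use logarithms as coordinates. Distances are outer distances in the maximum norm $|\cdot|$, and $\dist(x,\emptyset)=\infty$. We write $f\lesssim g$ if $f\le Kg$ for a constant $K$, and $f\approx g$ if also $g\lesssim f$. Logarithms have base $2$, and $x\vee r=\max(x,r)$. These relations and operations, as well as powers, are applied to vectors coordinatewise.

\subsection{Toric sets}

\begin{Def}
A \emph{polyhedron} is a finite union of closed convex polyhedra, possibly unbounded, given by affine inequalities with coefficients in $\F$. A map is \emph{PL} if its graph is a polyhedron. The \emph{support} of $x\in[0,\infty)^N$ is $\supp x=\{i:x_i\neq0\}$. A closed set $E\subset[0,\infty)^N$ is \emph{toric} if, for each $A$, the logarithms of its points with support $A$ form a polyhedron in $\R^A$. It is \emph{homogeneous} if these polyhedra are unions of cones, i.e., if $x^s\in E$ for all $x\in E$ and $s>0$.
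\end{Def}

\begin{Def}
Let $E$ be a compact homogeneous toric set. A continuous map $\varphi\colon E\to[0,1]^k$ is \emph{short} if its graph is a homogeneous toric set and $x\vee r=y\vee r$ implies $\varphi(x)\vee r=\varphi(y)\vee r$, for every $r>0$.
\end{Def}

\begin{remark}
These objects are given by finitely many linear inequalities over $\F$. A point $x\in E$ defines the arc with coordinates $t^{-\log x_i}$ in $E$. The equality $x\vee r=y\vee r$ means that the distance between the arcs of $x$ and $y$ is $O(t^{-\log r})$. Thus a short map is a PL map of exponents that does not decrease tangency orders.
\end{remark}

\begin{Lem}\label{lem:short}
\emph{(1)} A short map is Lipschitz.

\emph{(2)} Let $\varphi\ge0$ be a function on $E$ such that, on the points with any given support, either $\varphi=0$ or $\log\varphi$ is a homogeneous PL function of $\log x$. If $\varphi\approx f$ for a Lipschitz function $f$, then $\varphi$ is short.
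\end{Lem}

\begin{proof}
(1) Let $\varphi$ be a short function. The points $\log(x\vee r,r)$, where $x\in E$ and $0<r\le1$, form a finite union of closed convex cones. On this union $\log(\varphi(x)\vee r)$ is a well-defined continuous homogeneous PL function, hence it is Lipschitz. If $\varphi(x)>\varphi(y)$, then for $r=\varphi(x)/2$ we get
$$\frac{\varphi(x)-\varphi(y)}{4r}\le\log\frac{\varphi(x)}{\varphi(y)\vee r}\lesssim\frac{|x-y|}{r}.$$

(2) The function $\varphi$ is the uniform limit of $f(x^s)^{1/s}$ as $s\to\infty$, so it is continuous and at most $1$. If $x\vee r=y\vee r$, then $|f(x^s)-f(y^s)|\lesssim r^s$, which gives $\varphi(x)\vee r=\varphi(y)\vee r$.
\end{proof}

\subsection{H\"older complexes}

\begin{Def}\label{def:complex}
The \emph{H\"older complex} of height $0$ is the point $\R^0$. Let $E^-$ be a H\"older complex of height $n-1$, and let $w_1,\dots,w_q$ be short functions on $E^-$. Their \emph{stack} is the set of points $(x^-,y_1^+,y_1^-,\dots,y_q^+,y_q^-)$ with $x^-\in E^-$ and $y_j^\pm\ge0$, such that
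\begin{equation}\label{eq:stack}
\max(y_j^+,y_j^-)=w_j(x^-)\quad\text{for all }j,\qquad \min(y_i^-,y_j^+)=0\quad\text{for }i<j.
\end{equation}
The pair of coordinates $y_j^\pm$ is a \emph{band} of \emph{level} $n$ and of \emph{width} $w_j$. A \emph{cell} of the stack is a non-empty set consisting of all its points with a given support. A \emph{H\"older complex} of height $n$ is a closed union of cells of a stack. A closed union of its cells is a \emph{subcomplex}.

A band, of any level, is \emph{free} on a cell $\sigma$ if both its coordinates are in $\supp\sigma$. Its \emph{ratio} is then $y^+/y^-$. We write $\partial\sigma=\bar\sigma\setminus\sigma$.
\end{Def}

The fibre of the stack over $x^-$ is a broken line that runs through the bands in order, from $(0,w_j)$ through $(w_j,w_j)$ to $(w_j,0)$. The function $\sum_j(w_j+y_j^+-y_j^-)$ maps it homeomorphically onto the segment $[0,2\sum_jw_j]$.

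\begin{Exam}\label{ex:triangle}
One band of width $1$ gives the broken line $\max(a,b)=1$. One band of width $a^\beta$ over it, where $\beta\ge1$, gives a $\beta$-H\"older triangle $T$. A short function $w$ on $T$ plays the role of a pizza of \cite{BFGG}. In the stack of $w$, the subcomplex $\{y^+=0\}\cup\{y^-=0\}$ is equivalent to the union of $T$ and the graph of $w$.
\end{Exam}

\begin{Lem}\label{lem:cell}
Let $\sigma$ be a cell of a H\"older complex $E$.
\begin{enumerate}
\item The ratios of the free bands map $\sigma$ homeomorphically onto $(0,\infty)^{\dim\sigma}$. Each short function, in particular each coordinate, either vanishes on $\sigma$, or its logarithm is a homogeneous PL function of the logarithms of the ratios.
\item For $x\in E$ we have $\dist(x,\bar\sigma)=\max\{x_i:i\notin\supp\sigma\}$, where $\max\emptyset=0$.
\item If $y,z\in\sigma$, $y\vee r\approx z\vee r$, and both points are at distance $\gtrsim r$ from $\partial\sigma$, then $y\approx z$.
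\end{enumerate}
\end{Lem}

\begin{proof}
We use induction on the height $n$. Let $\sigma^-$ be the cell of $E^-$ under $\sigma$.

(1) Each width of level $n$ is either zero or positive on $\sigma^-$. By (\ref{eq:stack}), at most one band of level $n$ is free on $\sigma$, and each of the other bands is identically $(w_j,0)$ or $(0,w_j)$. In a free band with ratio $t$ we have $y^\pm=w\min(1,t^{\pm1})$. This proves the statement for the coordinates. The subset of $\sigma$ where a short function is positive is open. It is also closed, its logarithm being the projection of a polyhedron. So it is empty or equal to $\sigma$.

(2) Let $r$ be at least the right side. It is enough to find $z\in\bar\sigma$ with $z\vee r=x\vee r$. Choose $z^-$ by induction. Since the widths are short, each of them either has equal values at $x^-$ and $z^-$, or is at most $r$ at both points. In the second case the band imposes no condition. In the first case we copy the coordinates of $x$ if the band is free on $\sigma$. If it is not free, then the coordinate that vanishes on $\sigma$ is at most $r$ at $x$, and the required equality holds automatically.

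(3) Let $r'$ be the smaller coordinate of a free band at $y$. Replace it by $0$, and keep the quotients $y_j^\pm/w_j$ at higher levels. By induction on the level, $y\vee r'$ does not change, and the new point is in $\partial\sigma$. Thus both coordinates of every free band are at least $\dist(y,\partial\sigma)$. It follows that $y$ and $z$ have comparable ratios, and (1) applies.
\end{proof}

By (1), we may \emph{move a point in its cell} by changing its ratios. If they are multiplied by bounded factors, or by factors tending to $1$, then the same happens to all coordinates.

For a set $I$ of coordinates, $J$ will always denote its complement. Let $E^I$ be the set of $x\in E$ such that each coordinate in $I$ is positive and larger than each coordinate in $J$. Let $\tau_I$ be the vector of the logarithms of the ratios of the bands with both coordinates in $I$. We also regard $\tau_I$ as a linear function of $\log x$.

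\begin{Lem}\label{lem:large}
On $E^I$ we have $x_I=\psi_I(\tau_I(x))$ for a continuous map $\psi_I$ with an open domain. The map $\log\psi_I$ is locally linear outside finitely many hyperplanes, called \emph{creases}.
\end{Lem}

\begin{proof}
Let $x,x'\in E^I$ have the same $\tau_I$, and let $r=|x'_J|\ge|x_J|$. We show that $x\vee r=x'\vee r$ by induction on the level. If a band has a coordinate in $I$, then its width at $x'$ exceeds $r$, hence equals its width at $x$. If only one of its coordinates is in $I$, that coordinate equals the width. If both are, they are determined by the width and the ratio. Thus $x_I=x'_I$. Moving $x$ in its cell, we get the remaining statements from Lemma \ref{lem:cell}(1).
\end{proof}

\subsection{H\"older complexes of a definable set}

\begin{Def}
A \emph{marked set} is a compact set $X$ with a Lipschitz map $f\colon X\to[0,\infty)^k$, where $k\ge0$. Marked sets $(X,f)$ and $(X',f')$ are \emph{equivalent} if $f\approx f'\circ h$ for a bi-Lipschitz homeomorphism $h\colon X\to X'$. A \emph{marked H\"older complex} is a H\"older complex marked by a short map.
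\end{Def}

A closed subset can be marked by the distance to it. We need two results of Valette \cite{V05,V08,V21}.

\begin{Teo}[Valette]\label{teo:valette}
\emph{(1)} A subset of $\R^n$ with empty interior is mapped, by a bi-Lipschitz homeomorphism of $\R^n$, into the union of the graphs of finitely many Lipschitz functions on $\R^{n-1}$.

\emph{(2)} For a function $f\ge0$ on $\R^n$ there is a finite partition of $\R^n$ such that, on each piece, either $f=0$ or $f\approx\prod_l\dist(x,A_l)^{\alpha_l}$. Here the product is finite, the sets $A_l$ are closed, the distances are positive on the piece, and $\alpha_l\in\F$.
\end{Teo}

\begin{Prop}\label{prop:existence}
Every marked set $(X,f)$ with $X\subset\R^n$ is equivalent to a marked H\"older complex of height $n$, called a \emph{H\"older complex of} $(X,f)$.
\end{Prop}

\begin{proof}
The case $n=0$ is trivial. For $n>0$, apply Theorem \ref{teo:valette}(2) to the components of $f$, extended by zero. Let $\mathcal A$ consist of $X$, the pieces, and the sets $A_l$. By Theorem \ref{teo:valette}(1), we may assume that the boundaries of all these sets lie in the graphs of Lipschitz functions $\xi_0\le\dots\le\xi_q$. Let $A_{lj}\subset\R^{n-1}$ be the projection of the intersection of $A_l$ with the graph of $\xi_j$.

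Mark the projection $X^-$ of $X$ by the functions $\omega_j=\xi_j-\xi_{j-1}$ and by the distances to the non-empty sets $A_{lj}$. Consider also the projections of the intersections of the members of $\mathcal A$ with the graphs and with the open strips between them. They are Boolean combinations of closed sets, and we mark those closed sets. By induction there are a bi-Lipschitz homeomorphism $g^-\colon E^-\to X^-$ and short functions $w_j\approx\omega_j\circ g^-$. On their stack define
$$g(x)=\Big(g^-(x^-),\ \xi_0+\sum_j\frac{\omega_j}{2w_j}\,(w_j+y_j^+-y_j^-)\Big),$$
where the terms with $w_j=0$ are zero. This is a bijection onto the region over $X^-$ between $\xi_0$ and $\xi_q$, which contains $X$. With $\theta_j=\min(\omega_j,\max(0,x_n-\xi_{j-1}))$, its inverse is given by
$$y_j^+=\min\big(w_j,\,2w_j\theta_j/\omega_j\big),\qquad y_j^-=\min\big(w_j,\,2w_j(\omega_j-\theta_j)/\omega_j\big).$$
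The function $uv/w$ is Lipschitz on each cone $0\le u,v\le Kw$, so $g$ is bi-Lipschitz. The preimage of each member of $\mathcal A$ is a union of cells. In particular, $E=g^{-1}(X)$ is a H\"older complex.

The function $|x_n-\xi_j|\circ g$ is comparable to the maximum of the $y_i^-$ with $i\le j$ and the $y_i^+$ with $i>j$. Outside $A_l$ we have
$$\dist(x,A_l)\approx\min_j\max\big(|x_n-\xi_j(x^-)|,\ \dist(x^-,A_{lj})\big).$$
Hence each component of $f\circ g$ is comparable to a function $\varphi$ as in Lemma \ref{lem:short}(2), and $\varphi$ is short.
\end{proof}

\section{Lipschitz cells}\label{sec:cells}

Limits of sequences, and the relations $\lesssim$ and $\approx$ between sequences, are understood along a fixed non-principal ultrafilter. Such a limit is an ordinary limit of a subsequence. Closed sets converge in the sense of Kuratowski. A limit of sets from a definable family is definable \cite{Dries}.

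\subsection{Blow-ups}

\begin{Def}\label{def:lipcell}
Let $Z\subset P$ be compact subsets of $\R^n$, and let $U=P\setminus Z$. For centres $x_m\in\R^n$ and radii $r_m>0$, put
$$\hat P=\lim\,(P-x_m)/r_m,\qquad \hat Z=\lim\,(Z-x_m)/r_m.$$
The set $T=\hat P\setminus\hat Z$ is a \emph{blow-up} of $U$. A \emph{symmetry group} of this blow-up is a group $G$ that preserves $\hat P$ and $\hat Z$, acts freely on $T$, and is either a linear space $V$ of translations (possibly zero), or is generated by such a space and the positive dilations centred at $0$. We identify $T/G$ with $T\cap V^\perp$ in the first case, and with its intersection with the unit sphere in the second.

An \emph{open ball} is a set definably homeomorphic to $\R^c$ for some $c\ge0$. We say that $U$ is a \emph{Lipschitz cell over} $Z$ if $T/G$ is an open ball for each non-empty blow-up $T$ and each symmetry group $G$.
\end{Def}

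Thus $T$ consists of the limits of $(y_m-x_m)/r_m$ for $y_m\in U$ with $\dist(y_m,Z)\gtrsim r_m$. By a diagonal argument, the set of pairs $(\hat P,\hat Z)$ is closed under translations, dilations and limits.

\begin{Exam}
The interior of a convex body is a Lipschitz cell over its boundary. The interior of the disc $\{x^2+y^2=z^3,\ z\le1\}$ is not, since one of its blow-ups at the origin is a closed half-line.
\end{Exam}

\begin{Lem}\label{lem:invariance}
Let $h\colon(P,Z)\to(P',Z')$ be a bi-Lipschitz homeomorphism of pairs. If $P'\setminus Z'$ is a Lipschitz cell, then so is $P\setminus Z$.
\end{Lem}

\begin{proof}
Let $T\ne\emptyset$ and $G$ be as in Definition \ref{def:lipcell}. We may assume that $x_m\in P$: if $G$ contains dilations then $0\in\hat P$, and otherwise we may translate. The rescalings of $h$ converge to a definable bi-Lipschitz homeomorphism $H\colon(\hat P,\hat Z)\to(\hat P',\hat Z')$ with $H(0)=0$.

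For $v\in V$, replace $H$ by $\lim_{s\to\infty}\big(H(x+sv)-H(sv)\big)$. The limit exists by o-minimality, and maps $(\hat P,\hat Z)$ onto another limit pair of $(P',Z')$. It satisfies $H(x+tv)=H(x)+H(tv)$, hence $H(tv)=tH(v)$. Doing this for a basis of $V$, we get $H(x+v)=H(x)+Av$ for all $v\in V$, with $A$ linear and injective. If $G$ contains dilations, replace $H$ by $\lim_{s\to0}H(sx)/s$. Now $H$ conjugates $G$ to a symmetry group $G'$ of the blow-up $H(T)$, and $T/G\cong H(T)/G'$.
\end{proof}

\subsection{Patterns}

We now describe Lipschitz cells in a H\"older complex $E$ combinatorially.

\begin{Def}\label{def:pattern}
For $x\in E$ and $r>0$, let $I=I(x,r)=\{i:x_i>r\}$. The \emph{patterns} at $(x,r)$ are the sets $\{i:y_i\ge r\}$, for $y\in E$ with $y\vee r=x\vee r$. Let $\Pat=\Pat(x,r)$ be the set of patterns. The pair $(x,r)$ is \emph{conical} if $I$ and $\Pat$ do not change under small variations of $r$.

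For a band of level $n$ with no coordinate in $I$, and for $z\in[0,\infty)^J$, put
$$W(z)=\min_A\,\max\{z_i: i\notin A,\ i\text{ has level less than }n\},$$
where $A$ runs over the patterns containing neither coordinate of the band. If there are no such patterns, put $W=1$. Let $\Pi=\Pi(x,r)$ be the set of $z\in[0,\infty)^J$ such that $I\cup\supp z\in\Pat$, and $\max(z^+,z^-)=W(z)$ for each of these bands.

Let $Z\subset P$ be subcomplexes, and let $U=P\setminus Z$. Denote by $\Pi_P$ the set of $z\in\Pi$ such that $I\cup\supp z$ is contained in the support of a cell of $P$, and put $\Pi_U=\Pi_P\setminus\Pi_Z$. We say that $U$ is \emph{visible} at $(x,r)$ if $\Pi_U\neq\emptyset$.
\end{Def}

\begin{Def}\label{def:standard}
The set $U$ is \emph{standard over} $Z$ if, whenever it is visible at $(x,r)$,
\begin{enumerate}
\item[(i)] $\Pi_U$ is an open ball;
\item[(ii)] if $(x,r)$ is conical and $0\notin\Pi_U$, then $\Pi_U\cap\{|z|=1\}$ is an open ball.
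\end{enumerate}
\end{Def}

\begin{remark}\label{rem:finite}
The sets $\Pi_P$ and $\Pi_Z$ are rational polyhedra determined by finite sets of indices, so there are finitely many conditions. Each of them is a statement of PL topology. For example, by Lemma \ref{lem:core} below and o-minimal triviality, (i) holds exactly when, for small $\varepsilon$, the compact polyhedron $\{z\in\Pi_P:|z|\le1/\varepsilon,\ \dist(z,\Pi_Z)\ge\varepsilon\}$ is a PL ball whose boundary is its frontier in $\Pi_U$.
\end{remark}

\begin{Exam}
Let $\beta>1$ in Example \ref{ex:triangle}. At the vertex $a=0$, for $r<1$, the set $\Pi$ is a half-line and the open triangle is not visible. At a point with $0<a<1$, for $r=a^\beta$, the set $\Pi$ is the broken line $\max(z^+,z^-)=1$, and the open triangle corresponds to its interior.
\end{Exam}

To pass between points and sequences, let $\Gamma$ be the ordered $\F$-vector space of real sequences modulo bounded ones. The linear inequalities defining $E$ define its points over $\Gamma$. Writing a point of a cone as a non-negative combination of generators, we see that these points are exactly the $\approx$-classes of sequences in $E$. By Fourier--Motzkin elimination, a first-order statement about homogeneous linear inequalities holds over $\Gamma$ exactly when it holds over $\R$. Also, a real pair $(x,r)$ satisfies the same such statements as the class of $(x^m,r^m)$. We refer to these facts as \emph{transfer}.

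\begin{Lem}\label{lem:blowup}
Let $x_m\in E$ and $r_m>0$. Let $I$, $\Pat$ and $\Pi$ be defined by the class of $(x_m,r_m)$ over $\Gamma$, so that $I=\{i:x_{m,i}/r_m\to\infty\}$. For the centres $(x_{m,I},0)$ and the radii $r_m$ we have $\hat E=C\times S\subset\R^I\times\R^J$, where:
\begin{enumerate}
\item Some linear map takes $C$ homeomorphically onto a vector space. If $\tau_I(x_m)$ stays away from the creases, then $C$ is itself a linear space.
\item There is a homeomorphism $S\to\Pi$ preserving supports. It commutes with dilations if $S$ is a cone.
\item For a subcomplex $P$ we have $\hat P=C\times S_P$, where $S_P$ corresponds to $\Pi_P$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $y_m,y'_m\in E$ be at distance $\lesssim r_m$ from $x_m$. They lie in $E^I$, and $\tau_I(y_m)-\tau_I(y'_m)\to0$. Move $y'_m$ in its cell so that the two values of $\tau_I$ become equal. Its coordinates are multiplied by factors tending to $1$, and by Lemma \ref{lem:large} its $I$-part becomes that of $y_m$. Hence $\hat E$ is a product $C\times S$.

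(1) Consider the differences $y^+-y^-$ in the bands with both coordinates in $I$. Together with a point of $S$ they determine a point of $\hat E$, in a Lipschitz way. This follows by induction on the level, since the widths are Lipschitz. Moving $x_m$ in its cell one level after another, we can change these differences by arbitrary amounts $O(r_m)$, and this displaces the point by $O(r_m)$. So they give the required linear map.

Away from the creases, the $I$-parts of the points near $x_m$ are the coordinatewise products $x_{m,I}2^v$, with $v$ in a fixed linear space. At distance $\lesssim r_m$ we have $|v_i|\lesssim r_m/x_{m,i}$, so replacing $2^v$ by its linear part makes an error $o(r_m)$. Thus $C$ is a limit of linear spaces.

(2) If only $y_m\vee r_m\approx x_m\vee r_m$, then a bounded move in the cell of $y_m$ brings it to distance $\lesssim r_m$ from $x_m$. Therefore the sets $I\cup\supp z$, for $z\in S$, are exactly the patterns.

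For a band with no coordinate in $I$, the move in the first paragraph shows that $\hat w=\lim w/r_m$ is a Lipschitz function of the coordinates of $z\in S$ of lower levels. So $S$ satisfies (\ref{eq:stack}) with continuous widths $\hat w$, the coordinates in $I$ being infinite. Call \emph{parameters} of $z$ the ratios of the bands with both coordinates in $\supp z$, and the coordinates in $\supp z$ whose partner in the band lies in $I$. They determine $z$ among the points with the same support. By bounded moves, one level after another, they can be given arbitrary positive values without changing the support.

It follows by induction on $n$ that, in the projection of $S$ to the first $n$ levels, the closure of the set of points with a given support consists of all points whose support is contained in it. Consequently, $\hat w(z)=0$ exactly when the part of $\supp z$ of lower levels is contained in a pattern missing the band. This is also the condition for $W$ to vanish. Multiplying each such band by $W/\hat w$, one level after another, we get a homeomorphism $S\to\Pi$ that preserves supports and parameters. If $S$ is a cone, then $I\in\Pat$, and all the functions $\hat w$ and $W$ are homogeneous of degree one.

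(3) This follows from Lemma \ref{lem:cell}(2).
\end{proof}

In particular, $U$ is visible at the class of $(x_m,r_m)$ exactly when the corresponding blow-up is non-empty.

\begin{Prop}\label{prop:criterion}
For subcomplexes $Z\subset P$, the set $U=P\setminus Z$ is a Lipschitz cell over $Z$ if, and only if, it is standard over $Z$.
\end{Prop}

\begin{proof}
Let $U$ be standard, and let $T\ne\emptyset$ and $G$ be as in Definition \ref{def:lipcell}. Up to translation, $T=C\times S_U$, where $S_U=S_P\setminus S_Z$. By transfer and (i), $S_U$ is an open ball. The coordinates in $J$ are bounded below on $\hat P$, so $V\subset\R^I$ and $V$ preserves $C$. By Lemma \ref{lem:blowup}(1), $C/V$ is an open ball, and so is $T/V$.

If $G$ contains dilations, take the centres $x_m$ in $P$, and replace $r_m$ by $r_m/\lambda_m$, where $\lambda_m\to\infty$ slowly. This replaces $\hat E$ by its tangent cone at $0$, and does not change $\hat P$ and $\hat Z$. Each quotient $x_{m,i}/r_m$ now tends to $0$ or $\infty$, so the new sets $C$ and $S$ are cones. For a fixed point over $\Gamma$, the sets $I$ and $\Pat$ jump at finitely many radii. Replacing $\lambda_m$ by a suitable power, we may thus assume that the class of $(x_m,r_m)$ is conical. As $G$ acts freely, $0\notin S_U$. By transfer and (ii), $T/G\cong(C/V)\times(S_U/\R_{>0})$ is an open ball.

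Conversely, let $U$ be a Lipschitz cell which is visible at $(x,r)$. Put $r_m=r^m$, and obtain $x_m$ by moving $x^m$ in its cell so that $\tau_I$ changes by a fixed generic vector. Then $C$ is a linear space, and $\Pi_U\cong T/C$ is an open ball. If $(x,r)$ is conical, divide $r_m$ by a slowly and subexponentially growing $\lambda_m$. This keeps $I$ and $\Pat$, and makes $S$ a cone. The group generated by $C$ and the dilations gives (ii).
\end{proof}

\begin{Cor}\label{cor:cells}
Each cell $\sigma$ of a H\"older complex is standard over $\partial\sigma$.
\end{Cor}

\begin{proof}
By Lemma \ref{lem:cell}(3), all points of $S_\sigma$ have the same support. Their parameters identify a non-empty $S_\sigma$ with $(0,\infty)^c$. In the conical case dilations fix some of the parameters and multiply the others, so the quotient is also an open ball.
\end{proof}

\section{Families of polyhedra}\label{sec:PL}

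A PL map $M\to B$ is a \emph{submersion} if near each point it is PL isomorphic over $B$ to the projection $B\times\R^c\to B$. If a half-space is also allowed in place of $\R^c$, it is a \emph{submersion with boundary}. We use two known theorems.

\begin{Teo}\label{teo:PL}
\emph{(1) (Shiota \cite{Shiota}.)} Compact polyhedra that are definably homeomorphic in some o-minimal structure over $\R$ are PL homeomorphic.

\emph{(2)} A proper submersion, with or without boundary, is a locally trivial PL bundle. In particular, it is trivial over each simplex in its base.
\end{Teo}

For (2) without boundary see \cite[Part III, \S1]{Buon}. The case with boundary follows by passing to the fibrewise double and applying Hudson's extension theorem for isotopies with several parameters \cite{Hudson}. Our structure has an o-minimal expansion containing the exponential \cite{Speissegger}, so (1) applies also to compact polyhedra whose exponentials are definably homeomorphic.

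\begin{remark}
A trivialization over a simplex $\Delta$ given by (2) has real coefficients, but it can be chosen over $\F$. Take triangulations over $\F$ of the bundle and of the product for which both projections to $\Delta$ are simplicial, and subdivide them so that the trivialization is simplicial too. Move the new vertices slightly, inside their open carrier simplices, to points with coordinates in $\F$: first in $\Delta$, then in the fibres over the moved vertices. The same correspondence of vertices is a trivialization over $\F$.
\end{remark}

\begin{Lem}\label{lem:core}
Let $F$ be an open ball, and let $\nu\colon F\to[0,\infty)$ be a proper continuous function definable in an o-minimal expansion of the structure. For large $R$, the pair $(\{\nu\le R\},\{\nu=R\})$ is homeomorphic, definably in that expansion, to a closed ball and its boundary.
\end{Lem}

\begin{proof}
Triangulate the function $1/(1+\nu)$ on the sphere $F\cup\{\infty\}$ (see \cite{Coste}). By Theorem \ref{teo:PL}(1) we get a PL sphere, in which $\{\nu\ge R\}\cup\{\infty\}$ is a cone neighbourhood of a vertex. The closure of its complement is a ball by Newman's theorem \cite[Corollary 3.13]{RS}.
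\end{proof}

\begin{Lem}\label{lem:cancel}
If the composition $M\times\R\to M\to B$ is a submersion, then so is $M\to B$.
\end{Lem}

\begin{proof}
Triangulate a chart at $(y,0)$ so that a segment of $\{y\}\times\R$ is an edge. Near an interior point of this edge, the chart conjugates translations along the edge to translations along a line in $\R^c$. Dividing by these translations we get a chart at $y$.
\end{proof}

\begin{Lem}\label{lem:alexander}
Let $B$ be a compact polyhedron.
\begin{enumerate}
\item Let $D$ and $D'$ be PL ball bundles over $B$. A PL isomorphism over $B$, defined on their boundary sphere bundles and over a subpolyhedron of $B$, extends to a PL isomorphism $D\to D'$ over $B$.
\item Each PL sphere bundle over $B$ is the boundary of a ball bundle.
\item Let $D\subset B\times\R^J$ be a ball bundle, such that $\max_j\ell_j=0$ on its boundary $L$. The identity of $2^L$ extends to a fibre-preserving bi-Lipschitz homeomorphism from $2^D$ onto the family of cones $\{\theta z: z\in2^{L_\tau},\ 0\le\theta\le1\}\cup\{0\}$, $\tau\in B$.
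\end{enumerate}
Here the empty set is regarded as the boundary sphere of a point.
\end{Lem}

\begin{proof}
This is the Alexander trick, applied to the simplices $\Delta$ of $B$ in order of dimension. In (1), both bundles over $\Delta$ are products $\Delta\times[-1,1]^c$, and the map is already defined on the boundary of the product. Its cone extension preserves the projection to $\Delta$, which is linear. In (2), trivialize the sphere bundle over $\Delta$, extend the trivialization by (1) to the ball bundle over $\partial\Delta$, and attach $\Delta\times[-1,1]^c$.

In (3), identify $\Delta$ with a cube by a PL map. The exponential of a trivialization identifies the part of $2^D$ over $\Delta$ with a product of two cubes, by a definable bi-Lipschitz map. Its restriction to $2^L$, extended radially in each fibre, does the same for the family of cones. Cone as in (1). Both total spaces are compact and locally bi-Lipschitz to polyhedra, so the resulting piecewise bi-Lipschitz homeomorphism is bi-Lipschitz.
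\end{proof}

\begin{Lem}\label{lem:fill}
Let $M\to H$ and $M'\to H$ be submersions of polyhedra onto a vector space. Suppose that, over a dense subset of $H$, the exponentials of their fibres are open balls. Let $f$ be a PL isomorphism over $H$ between subpolyhedra of $M$ and $M'$ with bounded complements. Then some PL isomorphism $M\to M'$ over $H$ agrees with $f$ outside a bounded set.
\end{Lem}

\begin{proof}
Let $H_0\subset H$ be a cube containing the projections of both complements in its interior. Let $\nu$ be the norm on $M$, and let $\nu'\ge0$ be a PL extension of $\nu\circ f^{-1}$ to $M'$. Decompose the part of $M$ over $H_0$ into a complex of convex polyhedra on which $\nu$ and the projection are affine. For large $R$, each point with $\nu=R$ is interior to an unbounded member of this complex. A recession direction of that member is vertical, and $\nu$ increases along it. So near this point $M$ is the product of $\{\nu=R\}$ and a line, over $H_0$.

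By Lemma \ref{lem:cancel} and Theorem \ref{teo:PL}(2), $\{\nu\le R\}$ is a bundle over $H_0$ with boundary $\{\nu=R\}$. Lemma \ref{lem:core} and Theorem \ref{teo:PL}(1), applied to one fibre, show that it is a ball bundle. The same holds for $\{\nu'\le R\}$. For large $R$, the map $f$ identifies the boundaries of these bundles and their parts over $\partial H_0$. Apply Lemma \ref{lem:alexander}(1).
\end{proof}

The last lemma reduces families with bounded fibres to families over a compact base.

\begin{Lem}\label{lem:retraction}
Consider finitely many polyhedra in $\R^k\times\R^J$ with bounded projections to $\R^J$. There is a PL retraction $c$ of $\R^k$ onto a compact polyhedron such that $(\tau,\xi)$ and $(c(\tau),\xi)$ always belong to the same given polyhedra, and $c$ is constant on the ray from $c(\tau)$ through $\tau$. In particular, a bounded PL function on a polyhedron is Lipschitz.
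\end{Lem}

\begin{proof}
Choose a complete simplicial fan in $\R^k$ such that the $\tau$-part of each defining inequality does not change sign on any cone. In each cone write $\tau=\sum\lambda_vv$, where $v$ runs over the generators, and put $c(\tau)=\sum\min(\lambda_v,K)v$ for a large integer $K$. Each of the linear forms either has equal values at $\tau$ and $c(\tau)$, or has large values of the same sign at both points. As $\xi$ is bounded, the inequalities are not affected. For the last statement apply this to the graph of the function.
\end{proof}

\section{Extension of bi-Lipschitz maps to Lipschitz cells}\label{sec:extension}

\begin{Teo}\label{teo:extension}
Let $U=P\setminus Z$ and $U'=P'\setminus Z'$ be Lipschitz cells over non-empty sets $Z$ and $Z'$, and let $h\colon Z\to Z'$ be a bi-Lipschitz homeomorphism. Suppose that, for all $z_m\in Z$ and $r_m>0$, the blow-up of $U$ at $(z_m,r_m)$ is non-empty exactly when the blow-up of $U'$ at $(h(z_m),r_m)$ is non-empty. Then $h$ extends to a bi-Lipschitz homeomorphism $P\to P'$.
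\end{Teo}

The proof occupies this section. We first replace each cell by a toric set that has no features smaller than the distance to $Z$. We then compare the two toric sets by a PL map in logarithmic coordinates.

Extend $h$ and $h^{-1}$ to Lipschitz maps $h_1$ and $h_2$ of the ambient spaces by McShane's formula. The embeddings $x\mapsto(x,h_1(x))$ of $P$ and $x'\mapsto(h_2(x'),x')$ of $P'$ reduce the theorem to the case where $Z=Z'$ and $h$ is the identity. By Proposition \ref{prop:existence} and Lemma \ref{lem:invariance}, we may assume that $P$, $P'$ and $Z$ are subcomplexes of one H\"older complex $E$. Add a level with one band of width $\dist(x,Z)$, and identify $E$ with the subcomplex $\{y^+=0\}$. Now $E\subset\R^N$ has one coordinate which is identically zero, and another one,
$$x_0=\dist(x,Z).$$
We regard $\R^N$ as a coordinate subspace of $\R^{N'}$ for $N'\ge N$.

\subsection{Thick models}

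Let $\mu_p(y)$ be the minimum of $y_0$ and the $p$-th largest coordinate of $y$. Thus $\mu_1(y)=y_0$, and $\mu_N=0$ on $E$.

\begin{Def}
A compact toric set $Q\subset\R^{N'}$ is \emph{$p$-thick} if the following holds.
\begin{enumerate}
\item[(T1)] All coordinates of $y\in Q$ are $\gtrsim\mu_p(y)$.
\item[(T2)] If $y\in Q$ and $\mu_p(y)>0$, then $I=\{i:y_i>\mu_p(y)\}$ consists of coordinates of $E$, we have $y_I=\psi_I(\tau_I(y))$, and $\tau_I$ is a submersion on $\log Q$ near $\log y$.
\end{enumerate}
A $p$-thick set $Q$ is a \emph{$p$-model} of $P$ if $Q$ and $P$ have the same points with $\mu_p=0$, and there is a bi-Lipschitz homeomorphism $P\to Q$ that fixes $Z$ pointwise and preserves $x_0$.
\end{Def}

Property (T2) is inherited by each smaller set $I'=\{i:y_i>r\}$, since $\tau_{I'}$ is a part of $\tau_I$.

Let $M$ be the polyhedron of logarithms of the points of $Q$ with all coordinates positive. For a vector $e$, put $M_e=\lim_{s\to\infty}(M-se)$. On any bounded set, $M-se$ coincides with $M_e$ for large $s$.

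\begin{Lem}\label{lem:slice}
Let $Q$ be $p$-thick, let $M_e\ne\emptyset$, and let $I=\{i:e_i>\min e\}$. Then $\tau_I$ is a surjective submersion on $M_e$, and $\ell_I$ is a function of $\tau_I(\ell)$ on $M_e$ which depends only on $E$ and $e$.

Let $F\subset\R^J$ be the fibre of $M_e$ over a point $\tau$ outside the creases. Take the centres $(b_s,0)$, where $b_s=\psi_I(\tau+s\tau_I(e))$, and the radii $r_s=2^{s\min e}$. Then the part of $\hat Q$ where all coordinates in $J$ are positive is $V\times2^F$, for a linear space $V$.
\end{Lem}

\begin{proof}
For $\ell\in M_e$ and large $s$, the point $y=2^{\ell+se}$ is in $Q$, and $\mu_p(y)\lesssim r_s$ by (T1). So (T2) applies to $I$. The image of $\tau_I$ is open and is a polyhedron, so it is the whole space. This proves the first statement.

The points $\tau+s\tau_I(e)$ stay away from the creases. As in Lemma \ref{lem:blowup}(1), the rescaled image of $\psi_I$ converges to a linear space $V$. If $y_s\in Q$ and $(y_s-(b_s,0))/r_s\to(v,z)$ with $z>0$, then $v\in V$, and $\log y_s-se$ tends to a point of $M_e$ over $\tau$. Hence $z\in2^F$. Conversely, each $v\in V$ is obtained from points $\tau_s\to\tau$, and each point of $F$ is a limit of points of the fibres over $\tau_s$, since $\tau_I$ is a submersion.
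\end{proof}

\begin{Prop}\label{prop:model}
The set $P$ has a $1$-model.
\end{Prop}

\begin{proof}
The set $P$ is its own $N$-model. Let $Q$ be a $(p+1)$-model, $1\le p<N$. For a set $I$ of $p$ coordinates of $E$ containing $x_0$, write $y=(b,z)\in\R^I\times\R^J$, and put
$$R(b)=\min_ib_i,\qquad Q^I=\{(b,z)\in Q:|z|<R(b)\}.$$
The sets $Q^I$ are disjoint, and $\mu_p=\mu_{p+1}$ outside their union. On $Q^I$ we have $\mu_p=R$ and $\mu_{p+1}=|z|$. So all coordinates of $z$ are comparable, $b=\psi_I(\tau)$ with $\tau=\tau_I(y)\in\R^k$, and $\tau$ is a submersion where $z\ne0$. We modify the sets $Q^I$ in turn by bi-Lipschitz maps that preserve $b$, keeping $Q$ $(p+1)$-thick, until $|z|\gtrsim R$ on each of them. The result is a $p$-model. By Lemma \ref{lem:invariance}, $Q\setminus Z$ remains a Lipschitz cell throughout. The constants $K_0$ and $K$ below are integer powers of $2$.

\smallskip
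\textit{Step 1. Conical ranges.} Write the inequalities defining the part $z\ne0$ of $Q^I$ in the variables $\log b$, $\log|z|$ and $\log(z/|z|)$. The last variable is bounded. Hence an inequality involving $\log|z|$ can become an equality only where $|z|$ is comparable to a certain monomial in $b$. Take the minimum of each of these monomials with $R$, add $R$ to the list, and sort the values at each $b$. We get functions
$$0=u_0<u_1\le\dots\le u_q=R$$
and a constant $K_0\ge2$ with the following properties. For $l\ge1$, $\log u_l$ is a PL function of $\log b\in\R^I$. In each range
\begin{equation}\label{eq:range}
K_0u_l(b)<|z|<u_{l+1}(b)/K_0
\end{equation}
the fibre $F_b$ of $Q^I$ over $b$ coincides with a cone. We are going to obtain $|z|\gtrsim u_l$ successively for $l=1,\dots,q$, without changing $Q^I$ where $|z|\ge u_l$.

\smallskip
\textit{Step 2. Maps to cones.} Let $u(b)$ have a PL logarithm. Consider a family of sets $D_b\subset\{|z|\le u(b)\}$ on which all coordinates are comparable to $u$. Suppose that their logarithms form a ball bundle over a polyhedron $B\subset\R^k$, and that the boundary $L_b$ of $D_b$ lies in $\{|z|=u\}$. Put $\tilde D_b=D_b\cup[1,\infty)L_b$.

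By Lemma \ref{lem:retraction}, the family $D_b/u$ is induced by $c$ from its restriction to the compact polyhedron $c(B)$. Lemma \ref{lem:alexander}(3), with extension by the identity, gives homeomorphisms $\kappa_{c(\tau)}$ from $\tilde D_b/u$ onto the cone $[0,\infty)L_b\cup\{0\}$. They and their inverses are Lipschitz jointly in $\tau$ and the point. For any $v(b)$ with a PL logarithm put
$$\kappa^v(b,z)=v\,\kappa_{c(\tau)}(z/v),\qquad z\in(v/u)\tilde D_b.$$
If $|\log b-\log b'|\le1$ and $v+|z|\lesssim R(b)$, then
\begin{equation}\label{eq:estimate}
\begin{split}
|\kappa^v(b,z)-\kappa^v(b',z')|&\lesssim|z-z'|+(v+|z|)\,|\log b-\log b'|\\
&\lesssim|z-z'|+|b-b'|.
\end{split}
\end{equation}
The fibrewise inverse of $\kappa^v$ satisfies the same estimate.

\smallskip
\textit{Step 3. The lowest range.} If no fibre contains $z=0$, then $|z|\ge u_1/K_0$ by (\ref{eq:range}), since $Q$ is closed. Otherwise $P$ has a cell with support $I$, so $0\in F_b$ for every $\tau\in\R^k$. Put $u=u_1/(4K_0)$ and $L_b=F_b\cap\{|z|=u\}$. By Lemma \ref{lem:cancel} and Theorem \ref{teo:PL}(2), the logarithms of the sets $L_b$ form a bundle $L$ over $\R^k$.

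If $L\ne\emptyset$, apply Lemma \ref{lem:slice} with $e_I=0$ and $e_J=(-1,\dots,-1)$. For generic $b$ we get $\hat Q=V\times[0,\infty)L_b$. Also $\hat Z=\emptyset$, because $x_0$ belongs to $I$. So the cone over $L_b$ is an open ball. By Lemma \ref{lem:core} and Theorem \ref{teo:PL}(1), $L$ is a sphere bundle.

We replace the cones $F_b\cap\{|z|\le u\}$ by balls of size $u$. Over the compact base of Lemma \ref{lem:retraction}, fill $L$ by a ball bundle $D$, using Lemma \ref{lem:alexander}(2). Triangulate $D$ so that $L$ is a full subcomplex, and so that the projection and the map $\xi=\log(z/u)$ on $L$ are linear on simplices. Extend $\xi$ linearly, by zero at the other vertices. Let $\zeta$ be the vector of barycentric coordinates of those other vertices. Then $(\xi,\zeta)$ embeds each fibre of $D$, and $\zeta=0$ exactly on $L$.

Add one coordinate $z_i$ to $J$ for each $\zeta_i$. On the old set $Q$ let $z_i$ be the minimum of all old coordinates. Induce $D$ to $\R^k$ by $c$, and embed it by the formulas $u2^\xi$ for the old coordinates in $J$, and $u2^{\min\xi-\zeta_i}$ for $z_i$. The inverse of $\kappa^u$ maps the cones onto these balls and fixes their boundaries. Extend it by the identity to all of $Q$. It is bi-Lipschitz: (\ref{eq:estimate}) applies to a moved point and any point at distance less than a small multiple of $u$ from it, and for other pairs it is enough that the displacement is at most $u$. The image is $(p+1)$-thick, and $|z|\gtrsim u_1$ on the new set $Q^I$.

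\smallskip
\textit{Step 4. The next range.} Suppose that $|z|\gtrsim u_l$, where $1\le l<q$. Put $u=2K_0u_l$ and $D_b=F_b\cap\{|z|\le u\}$. Let $\Omega$ be the set of $\tau$ for which $u_{l+1}>2K_0u$ and $D_b\ne\emptyset$. By (\ref{eq:range}), Lemma \ref{lem:cancel} and Theorem \ref{teo:PL}(2), $\Omega$ is open, and the logarithms of the sets $D_b$ form a bundle over $\Omega$ with boundary $\{|z|=u\}$.

We claim that, for a large $K\ge32K_0$, its fibres are balls where $u_{l+1}>Ku/4$. Apply Lemma \ref{lem:retraction} to the family $\log(D_b/u)$ over $\Omega\cap\{u_{l+1}\ge4K_0u\}$, and to convex polyhedra covering this base on which $\log b$, $\log u$ and $\log u_{l+1}$ are affine. Choose $K/4$ larger than all values of $u_{l+1}/u$ on the compact part of the base. If $u_{l+1}>Ku/4$ at $\tau$, then along the ray from $c(\tau)$ through $\tau$ the set $D_b/u$ is constant and $u_{l+1}/u\to\infty$. Let $e_I$ be the slope of $\log b$ on this ray, and let each component of $e_J$ be the slope of $\log u$. The fibre of $M_e$ over $\tau$ is $\log\tilde D_b$. If $\tau$ is outside the creases, Lemma \ref{lem:slice} gives $\hat Q=V\times\tilde D_b$, while $\hat Z=\emptyset$. So $\tilde D_b$ is an open ball, and $\log D_b$ is a PL ball by Lemma \ref{lem:core} and Theorem \ref{teo:PL}(1). The claim follows by local triviality.

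Apply Step 2 over $B=\Omega\cap\{u_{l+1}\ge Ku/2\}$, with $v=\max(u,u_{l+1}/K)$. Define $g$ as the fibrewise composition $(\kappa^v)^{-1}\circ\kappa^u$ on the points over $B$ with $|z|<u_{l+1}/K_0$, and as the identity elsewhere on $Q$. It replaces $F_b\cap\{|z|\le v\}$ by $(v/u)D_b$.

A point $y=(b,z)$ is moved only if $v=u_{l+1}/K>u$ and $|z|\le v$, and its displacement is at most $v$. For a small fixed $\varepsilon$, any point of $Q$ within distance $\varepsilon v$ of $y$ also lies over $B$ and satisfies $|z|<u_{l+1}/K_0$. For these pairs of points we have (\ref{eq:estimate}), and for more distant pairs the bound on the displacement suffices. Thus $g$ is Lipschitz. The same argument applies to $g^{-1}$.

In the modified region, $g(Q)$ is obtained from open subsets of $Q^I$ by multiplying $z$ by functions of $b$ with PL logarithms. Hence $g(Q)$ is $(p+1)$-thick. Finally, $|z|\gtrsim u_{l+1}$ on the new set $Q^I$. This holds by construction over $B$, by assumption where $u_{l+1}<Ku/2$, and by (\ref{eq:range}) over the remaining points, where $D_b=\emptyset$.
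\end{proof}

\subsection{Comparison of two thick models}

\begin{proof}[Proof of Theorem \ref{teo:extension}]
Let $Q$ and $Q'$ be $1$-models of $P$ and $P'$. Adding copies of the smallest coordinate, we place them in the same space. Their points with $y_0=0$ form $Z$. At the other points $y_0\approx\dist(y,Z)$, and all coordinates are $\gtrsim y_0$. Put $M=\log(Q\setminus Z)$ and $M'=\log(Q'\setminus Z)$.

Let $\Sigma=\{e:M_e\ne\emptyset\}$. It is the union of the recession cones of the convex pieces of $M$, and $M$ lies within a bounded distance of $\Sigma$. Let $y_s=2^{\ell+se}\in Q\setminus Z$, $s\to\infty$. Apply the hypothesis of the theorem to the nearest points of $Z$ and the radii $y_{s,0}$. We get $y'_s\in Q'$ with $|y'_s-y_s|\lesssim y_{s,0}\approx y'_{s,0}$, hence $y'_s\approx y_s$. By symmetry, $M$ and $M'$ have the same set $\Sigma$.

Call a PL homeomorphism $f$ between subpolyhedra of $M$ and $M'$ \emph{admissible} if, for some $K$,
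\begin{equation}\label{eq:admissible}
|f(\ell)-\ell|\le K,\qquad\text{and}\qquad f(\ell)_i=\ell_i\ \text{ whenever }\ \ell_i-\ell_0\ge K.
\end{equation}
The inverse of an admissible map is admissible. By descending induction on $d$, we construct a union $\Sigma_d\subset\Sigma$ of cones of dimension at most $d$, and an admissible map whose domain and image contain all points of $M$ and $M'$ sufficiently far from $\Sigma_d$. We start with $\Sigma$ and the empty map, and end with $\Sigma_{-1}=\emptyset$.

\smallskip
\textit{Extension near one cone.} Given $\Sigma_d$ and $f$, subdivide $\Sigma_d$ into simplicial cones. We require that the differences $e_i-e_j$ have constant signs on each open cone, and likewise the linear parts of the inequalities defining $M$, $M'$ and the graph of $f$, the last evaluated at $(e,e)$. Let $\Sigma_{d-1}$ be the union of the cones of dimension less than $d$.

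Let $\alpha$ be a $d$-dimensional cone, $\Lambda$ its linear span, and $e$ a relative interior point. The polyhedra $M_e$ and $M'_e$ are invariant under translations by $\Lambda$. The translates of $f$ converge to a $\Lambda$-equivariant PL homeomorphism $f_e$. Its domain and image contain all points of $M_e$ and $M'_e$ sufficiently far from $\Lambda$. We have $\min e=e_0$, and by (\ref{eq:admissible}) the map $f_e$ preserves the coordinates in $I=\{i:e_i>e_0\}$, hence also $\tau_I$.

Let $\Lambda_0=\Lambda\cap\ker\tau_I$. By Lemma \ref{lem:slice}, a vector in $\Lambda_0$ has zero $I$-part, and its components in $J$ are equal to each other. So $\Lambda_0$ is either zero or the line corresponding to dilations of the coordinates in $J$. Choose a complement $H$ of $\tau_I(\Lambda)$. Let $M^*$ be the set of $\ell\in M_e$ with $\tau_I(\ell)\in H$, and with $\ell_0=0$ if $\Lambda_0\neq0$. Then $M_e=M^*\times\Lambda$, and $\tau_I\colon M^*\to H$ is a surjective submersion by Lemmas \ref{lem:slice} and \ref{lem:cancel}.

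The exponentials of its generic fibres are open balls. Indeed, in Lemma \ref{lem:slice} we have $\hat Q\setminus\hat Z=V\times2^F$, and $V$ preserves $\hat Z$ by Lemma \ref{lem:blowup}. So $2^F$ is an open ball. If $\Lambda_0\ne0$, then $2^F$ is invariant under dilations. Passing to the tangent cones at $0$ does not change $\hat Q\setminus\hat Z$ and makes $\hat Z$ invariant too. So $2^F/\R_{>0}$ is an open ball.

The same holds for $M'$. For $\ell\in M^*$ write $f_e(\ell)=f^*(\ell)+\theta(\ell)$, where $f^*(\ell)\in M'^*$ and $\theta(\ell)\in\Lambda_0$. Apply Lemma \ref{lem:fill} to $f^*$, extend $\theta$ to a PL map $M^*\to\Lambda_0$, and extend their sum $\Lambda$-equivariantly. We obtain a PL homeomorphism $g_\alpha\colon M_e\to M'_e$ which agrees with $f_e$ far from $\Lambda$. It has bounded displacement and preserves $\tau_I$, hence it preserves $\ell_I$.

\smallskip
\textit{Gluing.} Let $K_1$ bound the displacements of $f$ and of all $g_\alpha$. Choose $K_2$ so that $f$ and $f^{-1}$ are defined at distance at least $K_2$ from $\Sigma_d$, and $g_\alpha^{\pm1}=f_e^{\pm1}$ at distance at least $K_2$ from $\Lambda$. Consider the $(K_2+2K_1)$-neighbourhoods of the cones $\alpha$. Sufficiently far from $\Sigma_{d-1}$ they are disjoint, and in each of them the distances to $\alpha$ and to $\Lambda$ agree. Moreover, there $M$, $M'$ and $f^{\pm1}$ coincide with $M_e$, $M'_e$ and $f_e^{\pm1}$, since each of our linear forms that does not vanish on $\alpha$ is large.

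Far from $\Sigma_{d-1}$, define a new map as $g_\alpha$ in these neighbourhoods and as $f$ outside them. The same rule applied to $g_\alpha^{-1}$ and $f^{-1}$ gives its inverse. It is admissible, because near $\alpha$ it preserves $\ell_I$, and the differences $\ell_j-\ell_0$, $j\in J$, are bounded. This completes the induction, and we have an admissible homeomorphism $f\colon M\to M'$.

\smallskip
\textit{The Lipschitz estimate.} Define $g\colon Q\to Q'$ as $g(y)=2^{f(\log y)}$ outside $Z$ and as the identity on $Z$. By (\ref{eq:admissible}), $|g(y)-y|\lesssim y_0$. This gives $|g(y)-g(y')|\lesssim|y-y'|$ when $|y-y'|\ge\varepsilon y_0$, for any fixed $\varepsilon>0$. If $|y-y'|<\varepsilon y_0$ and $\varepsilon$ is small, then $|\log y-\log y'|\lesssim|y-y'|/y_0$. Write $g(y)_i=y_i2^{\eta_i(\log y)}$. The function $\eta_i$ is bounded and PL, hence Lipschitz by Lemma \ref{lem:retraction}. Either it vanishes at both points, or $y_i\lesssim y_0$. In both cases $|g(y)_i-g(y')_i|\lesssim|y-y'|$. The same argument applies to $g^{-1}$. The composition $P\to Q\to Q'\to P'$ is the required extension.
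\end{proof}

\section{Main Theorem}\label{sec:main}

\subsection{Subdivisions}

By Lemma \ref{lem:cell}(1), the preimage of a subcomplex under a short map of H\"older complexes is a subcomplex.

\begin{Def}\label{def:subdivision}
A short map $\varphi\colon E'\to E$ of H\"older complexes is a \emph{subdivision} if the following holds for each cell $\sigma$ of $E$.
\begin{enumerate}
\item[(S1)] $\dist(x,\varphi^{-1}(\bar\sigma))=\dist(\varphi(x),\bar\sigma)$ for all $x\in E'$.
\item[(S2)] The set $\varphi^{-1}(\sigma)=\varphi^{-1}(\bar\sigma)\setminus\varphi^{-1}(\partial\sigma)$ is standard over $\varphi^{-1}(\partial\sigma)$.
\item[(S3)] This set is visible at $(x,r)$ exactly when $\sigma=\bar\sigma\setminus\partial\sigma$ is visible at $(\varphi(x),r)$.
\end{enumerate}
Marked H\"older complexes $(E_1,f_1)$ and $(E_2,f_2)$ have a \emph{common subdivision} if there are subdivisions $\varphi_1\colon E'\to E_1$ and $\varphi_2\colon E'\to E_2$ with $f_1\circ\varphi_1=f_2\circ\varphi_2$.
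\end{Def}

\begin{remark}
This definition is combinatorial. By Lemma \ref{lem:cell}(2), both sides of (S1) are minima of maxima of coordinates, so (S1) and (S3) are statements about finitely many linear inequalities in the exponents. Condition (S2) says that finitely many explicit polyhedra are balls (Remark \ref{rem:finite}). A subdivision is usually not injective.
\end{remark}

\begin{Teo}\label{teo:realization}
A short map $\varphi\colon E'\to E$ is a subdivision if, and only if, there is a bi-Lipschitz homeomorphism $h\colon E'\to E$ with $h\approx\varphi$.
\end{Teo}

\begin{proof}
Suppose that $h$ exists. Then $\varphi^{-1}(\sigma)=h^{-1}(\sigma)$. By Lemma \ref{lem:cell}(2), both sides of (S1) are comparable to $\dist(h(x),\bar\sigma)$. Both are raised to the power $s$ when $x$ is replaced by $x^s$, so they are equal. Condition (S2) follows from Corollary \ref{cor:cells}, Proposition \ref{prop:criterion} and Lemma \ref{lem:invariance}. The blow-up of $h^{-1}(\sigma)$ at $(x^m,r^m)$ is non-empty exactly when the blow-up of $\sigma$ at $(h(x^m),r^m)$ is. Since $h(x^m)\approx\varphi(x)^m$, transfer gives (S3).

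Conversely, let $\varphi$ be a subdivision. Enumerate the cells of $E$ in order of non-decreasing dimension. We define $h$ over one cell at a time. The first cell is a point. Its preimage is compact, non-empty by (S1), and is one of its own blow-ups up to translation. By (S2) and Proposition \ref{prop:criterion} it is a point.

Let $\sigma$ be a later cell, and let $Z\supset\partial\sigma$ be the union of the preceding cells. Put $\sigma'=\varphi^{-1}(\sigma)$ and $Z'=\varphi^{-1}(Z)$, and suppose that a bi-Lipschitz homeomorphism $h\colon Z'\to Z$ with $h\approx\varphi$ is given. By (S1),
\begin{equation}\label{eq:dist}
\dist(y,Z')=\dist(\varphi(y),Z),\qquad\dist(y,\varphi^{-1}(\partial\sigma))=\dist(\varphi(y),\partial\sigma).
\end{equation}

We first show that $\sigma'$ is a Lipschitz cell over $Z'$. Let $y'_m,y''_m\in\sigma'$ represent points of one blow-up of $\sigma'$ over $\varphi^{-1}(\partial\sigma)$, with radii $r_m$. Since $\varphi$ is Lipschitz, (\ref{eq:dist}) and Lemma \ref{lem:cell}(3) give $\varphi(y'_m)\approx\varphi(y''_m)$. Hence $\dist(y'_m,Z')\approx\dist(y''_m,Z')$. So the blow-up of $\sigma'$ over $Z'$ is either empty or equal to its blow-up over $\varphi^{-1}(\partial\sigma)$. By Lemma \ref{lem:blowup} the same is true for the sets $\Pi_{\sigma'}$. Thus $\sigma'$ is standard over $Z'$, and Proposition \ref{prop:criterion} applies. The identity of $E$ is a subdivision by Corollary \ref{cor:cells}, so the same argument shows that $\sigma$ is a Lipschitz cell over $Z$.

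Next let $z_m\in Z'$ and $r_m>0$. Since $h(z_m)\approx\varphi(z_m)$, (S3) and transfer show that the blow-up of $\sigma'$ over $\varphi^{-1}(\partial\sigma)$ at $(z_m,r_m)$ is non-empty exactly when the blow-up of $\sigma$ over $\partial\sigma$ at $(h(z_m),r_m)$ is. Let $y'_m$ and $y_m$ represent points of these two blow-ups. Then
$$\varphi(y'_m)\vee r_m\approx\varphi(z_m)\vee r_m\approx h(z_m)\vee r_m\approx y_m\vee r_m,$$
so $\varphi(y'_m)\approx y_m$ by Lemma \ref{lem:cell}(3), and $\dist(y'_m,Z')\approx\dist(y_m,Z)$. Hence the blow-ups over $Z'$ and over $Z$ are also simultaneously non-empty.

By Theorem \ref{teo:extension}, $h$ extends to a bi-Lipschitz homeomorphism $Z'\cup\sigma'\to Z\cup\sigma$. For $y\in\sigma'$, let $z$ be a nearest point of $Z'$, and let $r=|y-z|$. Then
$$h(y)\vee r\approx h(z)\vee r\approx\varphi(z)\vee r\approx\varphi(y)\vee r.$$
Both $h(y)$ and $\varphi(y)$ are at distance $\gtrsim r$ from $Z\supset\partial\sigma$. By Lemma \ref{lem:cell}(3), $h(y)\approx\varphi(y)$, which completes the induction.
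\end{proof}

\begin{Exam}
Over the broken line of Example \ref{ex:triangle}, let $E'$ be the stack of the two widths $a^\beta$ and $a^\alpha$, where $\alpha\ge\beta$, and let $E$ be the stack of $a^\beta$. The formulas $y^\pm=\max(y_1^\pm,y_2^\pm)$ define a subdivision $E'\to E$. It is the simplification in \cite{B} that merges two adjacent H\"older triangles.
\end{Exam}

\subsection{Classification of compact sets and of germs}

\begin{Teo}\label{teo:main}
Let $(E_1,f_1)$ and $(E_2,f_2)$ be any H\"older complexes of two marked compact definable sets. These sets are definably outer bi-Lipschitz equivalent if, and only if, $(E_1,f_1)$ and $(E_2,f_2)$ have a common subdivision. Consequently, having a common subdivision is an equivalence relation, and its classes are in one-to-one correspondence with the Lipschitz types of marked compact definable sets.
\end{Teo}

\begin{proof}
By Lemma \ref{lem:cell}(1), a short map takes comparable values at comparable points. If $\varphi_1,\varphi_2$ form a common subdivision, Theorem \ref{teo:realization} gives homeomorphisms $h_i\approx\varphi_i$, and $h_2\circ h_1^{-1}$ is an equivalence.

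Conversely, let $h\colon E_1\to E_2$ be an equivalence. Apply Proposition \ref{prop:existence} to $E_1$ marked by the map $x\mapsto(x,h(x))$. We get a bi-Lipschitz homeomorphism $g\colon E'\to E_1$ and short maps $\varphi_1\approx g$ and $\varphi_2\approx h\circ g$. Since $E_1$ is closed and homogeneous, $\varphi_1(x)=\lim_{s\to\infty}g(x^s)^{1/s}$ belongs to $E_1$. Similarly, $\varphi_2$ maps into $E_2$. Both maps are subdivisions by Theorem \ref{teo:realization}. The maps $f_1\circ\varphi_1$ and $f_2\circ\varphi_2$ are comparable and homogeneous, hence equal.

The last statement follows from Proposition \ref{prop:existence}, since each marked H\"older complex is itself a marked compact definable set.
\end{proof}

For a closed germ $(X,0)$ marked by a germ of a non-negative Lipschitz map $f$, let $X_\varepsilon$ be the set $X\cap\{|x|\le\varepsilon\}$ marked by $(|x|,f)$. The following lemma is essentially Valette's link theorem \cite{V07}. We give a proof for marked germs.

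\begin{Lem}\label{lem:germ}
If two marked germs $X$ and $X'$ are equivalent, then $X_\varepsilon$ and $X'_{\varepsilon'}$ are equivalent for all small $\varepsilon$ and $\varepsilon'$.
\end{Lem}

\begin{proof}
Replace a representative of $X$ by a marked H\"older complex in which the origin is a cell $o$. The norms on $X$ and $X'$ become Lipschitz functions $\nu$ and $\nu'$ near $o$, both comparable to $|x-o|$. Define a local flow $\Phi_\lambda$, $\lambda>0$, one level after another. In a band whose width is positive at $o$, multiply by $\lambda$ the coordinate that vanishes at $o$. In the other bands keep the quotients $y^\pm/w$. For $\lambda$ in a compact interval, $\Phi_\lambda$ moves points in their cells by bounded factors, so it preserves the marking up to $\approx$. By induction on the level, as in Proposition \ref{prop:existence}, it is Lipschitz in $x$, and $|\Phi_\lambda(x)-\Phi_{\lambda'}(x)|\lesssim|\lambda-\lambda'|\,|x-o|$.

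Let $v(x)$ be the right derivative of $\Phi_\lambda(x)$ at $\lambda=1$. Along any definable arc $\gamma$ with $|\gamma(t)-o|=t$ we have $v(\gamma(t))=t\gamma'(t)+o(t)$. This again follows by induction on the level: a multiplied coordinate $z$ satisfies $tz'=z+o(t)$, the widths are Lipschitz, and a bounded quotient $\theta=y^\pm/w$ satisfies $t\theta'\to0$. So the derivative of $\nu$ in the direction $v$ equals $\nu+o(t)$ along $\gamma$. By curve selection, this derivative is $\gtrsim|x-o|$ near $o$. The same holds for $\nu'$.

Hence, for $0<\nu(x)\le\varepsilon$, the equation $\nu'(\Phi_\lambda(x))/\varepsilon'=\nu(x)/\varepsilon$ has a unique solution $\lambda(x)\approx1$, and $|\lambda(x)-\lambda(x')|\lesssim|x-x'|/|x-o|$. The map $x\mapsto\Phi_{\lambda(x)}(x)$ is Lipschitz. Its inverse is obtained by exchanging $\nu/\varepsilon$ and $\nu'/\varepsilon'$.
\end{proof}

In particular, the type of $X_\varepsilon$ does not depend on small $\varepsilon$. A H\"older complex of $X_\varepsilon$ is called a \emph{H\"older complex of the germ}.

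\begin{Teo}\label{teo:germs}
Let $X$ and $X'$ be closed definable germs of any dimension.
\begin{enumerate}
\item They are definably outer bi-Lipschitz equivalent if, and only if, their H\"older complexes have a common subdivision. The same holds for marked germs.
\item They are definably inner bi-Lipschitz equivalent if, and only if, the H\"older complexes of their normally embedded models have a common subdivision.
\item Germs $X,X'\subset\R^n$ are definably ambient bi-Lipschitz equivalent if, and only if, the H\"older complexes of the germ $(\R^n,0)$ marked by $\dist(x,X)$ and by $\dist(x,X')$ have a common subdivision.
\end{enumerate}
\end{Teo}

\begin{proof}
An equivalence $X_\varepsilon\to X'_\varepsilon$ preserves the origin, so (1) follows from Lemma \ref{lem:germ} and Theorem \ref{teo:main}. Every closed germ is definably inner bi-Lipschitz equivalent to a normally embedded one, on which the inner and outer metrics are comparable \cite{BM,CGM}. This gives (2). A bi-Lipschitz homeomorphism of $(\R^n,0)$ maps $X$ onto $X'$ exactly when it makes the two distance functions comparable, which gives (3).
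\end{proof}

\begin{remark}\label{rem:markov}
For surface germs the polyhedra in (S2) have dimension at most two, and recognizing balls is elementary. Thus Theorem \ref{teo:germs}(1) gives a combinatorial criterion for the outer equivalence of arbitrary surface germs, including the snakes of \cite{GS}. In general PL topology cannot be avoided. By Theorem \ref{teo:PL}(1), compact polyhedra are definably bi-Lipschitz equivalent exactly when they are PL homeomorphic, and by Markov's theorem \cite{Markov} no algorithm decides this relation.
\end{remark}

\end{document}
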